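# Cilleruelo's conjecture and roots of congruences to prime moduli over $\mathbb F_q[T]$

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the function field form of Cilleruelo's conjecture on the least common multiple of polynomial values. The result covers every separable irreducible polynomial of any degree $d\ge2$, over every fixed finite field that is large in terms of $d$. We also obtain the secondary term and a power-saving error. A main step is the equidistribution of roots of congruences of arbitrary degree to prime moduli.

## 1. Introduction

For a random $N$-element subset of $\{1,\dots,M\}$ with $N=o(M)$, the logarithm of the least common multiple is typically asymptotic to $N\log(M/N)$ [CRŠZ]. Buraczewski, Iksanov and Marynych [BIM] studied the fluctuations. The question behind this model is whether polynomial values behave in the same way, with $M\approx N^d$. Cilleruelo [C] conjectured that
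$$\log\operatorname{lcm}(f(1),\dots,f(N))\sim(d-1)N\log N$$
for every irreducible $f\in\mathbb Z[X]$ of degree $d\ge 2$.

### Previous results

Cilleruelo proved the case $d=2$. He also found a secondary term, using the equidistribution of roots of quadratic congruences to prime moduli [DFI, T]. For $d\ge3$ neither the conjecture nor this equidistribution is known. Maynard and Rudnick [MR] proved a lower bound of the right order, and Sah [S] improved it to $(1+o(1))N\log N$.

Put $k=\mathbb F_q$, $A=k[T]$ and $F=k(T)$. Let $\mathcal M_n$ be the set of monic polynomials of degree $n$. For $f\in A[X]$ put
$$L_f(n)=\operatorname{lcm}\{f(a):a\in\mathcal M_n\},\qquad V_f=\{g\in A:f(X+g)=f(X)\}.$$
Entin and Landsberg [EL], correcting a formulation of Leumi, conjectured that
$$\deg L_f(n)\sim \frac{d-1}{|V_f|}\,nq^n\qquad(n\to\infty)$$
for irreducible $f$ of degree $d\ge2$. They proved the upper bound. They also proved lower bounds with constant $(d-1)/d$, or $1$ under a mild hypothesis, in place of $(d-1)/|V_f|$. They established the conjecture for the "special" $f$, those for which $f(X)-f(Y)$ splits into linear factors. To my knowledge these are the best previous results.

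### New results

**Theorem 1.** For each $d\ge2$ there are $q_0(d)$ and $\delta=\delta(d)>0$ with the following property. Let $q\ge q_0(d)$, and let $f\in A[X]$ be irreducible and separable of degree $d$. Then
$$\deg L_f(n)=\frac{d-1}{|V_f|}\,nq^n+\kappa_f(n)\,q^n+O_{f,q}\big(q^{(1-\delta)n}\big),$$
where $\kappa_f$ is periodic. It is constant if $f$ is monic and its splitting field has constant field $k$. The same formula holds for the radical of $L_f(n)$.

The field is fixed and may be a prime field. The threshold $q_0$ depends neither on the characteristic nor on the coefficients of $f$. If the characteristic does not divide $d$, then separability is automatic and $|V_f|=1$.

Next let $K/F$ be separable of degree $D\ge2$, let $O$ be the integral closure of $A$ in $K$, and fix $0\ne B\in A$. Let $\mathcal P_m$ be the set of primes $\mathfrak p\nmid B$ of $O$ whose monic norm $N\mathfrak p$ is a prime of degree $m$. For $\gamma\in B^{-1}O$, let $r_\gamma(\mathfrak p)$ be the polynomial of degree $<m$ congruent to $\gamma$ modulo $\mathfrak p$. Fix a nontrivial additive character $\psi$ of $k$, and put $e(\sum x_iT^i)=\psi(x_{-1})$. Extend $\deg$ to $\overline F$ using a place above $\infty$.

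**Theorem 2.** There are $q_1(D)$ and $\eta=\eta(D)>0$ such that, for $q\ge q_1(D)$,
$$\sum_{\mathfrak p\in\mathcal P_m}e\Big(\frac{r_\gamma(\mathfrak p)}{N\mathfrak p}\Big)\ll_{q,K,B}q^{(1-\eta)m},$$
uniformly for $\gamma\in B^{-1}O\setminus F$ all of whose conjugates have degree at most $\eta m$.

Take $\gamma=u\alpha$, where $f(\alpha)=0$ and $0\neq u\in A$. By Weyl's criterion, the fractions $r/P$ with $P$ prime and $f(r)\equiv0\pmod P$ are equidistributed in $k((1/T))/A$. This is the analogue of the Duke–Friedlander–Iwaniec theorem in every degree. Linear combinations of roots give their joint distribution.

We also obtain a result on Chebyshev's problem of large prime factors, in every degree.

**Theorem 3.** Under the hypotheses of Theorem 1, let $0\le\sigma<\sigma'\le\delta$. The average over $a\in\mathcal M_n$ of the number of prime factors of $f(a)$ with degree in $((1+\sigma)n,(1+\sigma')n]$ tends to $\log\frac{1+\sigma'}{1+\sigma}$. In particular, a positive proportion of the values have a prime factor of degree greater than $(1+\delta/2)n$.

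The conjecture over $\mathbb Z$ is not settled here. Neither are the cases of small $q$ or inseparable $f$.

### Method

As in [BIM], one must show that primes larger than the sample size rarely divide two different values. There, independence gives this. Here we use two arguments.

For primes of degree slightly above $n$ we use Theorem 2. Its proof converts Weyl sums into short sums of Kloosterman type. This idea goes back to Hooley [H] and Heath-Brown [HB] for $X^3+2$; see also Welsh [W]. We bound the short sums by a theorem from the preprint [SS] of Sawin and Shusterman, who suggested that such bounds might apply to congruences of higher degree.

For larger primes we bound the dimension of the variety of collisions. Either its tangent space is small, or an auxiliary polynomial takes a value with a large square factor.

**Conventions.** The letters $P,\varpi$ denote monic primes of $A$, and $A_{<\ell}$ is the space of polynomials of degree $<\ell$. For $g\neq0$, $\operatorname{sq}(g)$ is the largest degree of a polynomial whose square divides $g$. The letter $C$ denotes constants depending **only on $d$ or $D$**. Thus $C^m\le q^{\epsilon m}$ once $q$ is large in terms of $\epsilon$ and the degree. Implied constants may also depend on $q,f,K,B$. The parameters $m,n,\ell$ are taken sufficiently large where needed.

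## 2. Tools

**Lemma 4.** Let $X\subset\mathbb A^N_{\bar k}$ be defined by equations of degree at most $D$. The number of points of $X\cap k^N$ at which $X$ has local dimension at most $s$ is at most $D^Nq^s$.

*Proof.* The degrees of the irreducible components sum to at most $D^N$. An irreducible affine variety $Y$ has at most $(\deg Y)q^{\dim Y}$ points in $k^N$. Both facts are standard consequences of Bézout's inequality [HS, Proposition 2.3]. ∎

Call a rational function $\rho\in(A/\varpi)(X)$ *simple* if it vanishes at infinity and has at most $D$ geometric poles, all of order one. We allow $\rho=0$. Put $\Psi_\rho(x)=e(\rho(x)/\varpi)$, with the value $0$ at poles.

**Theorem (Sawin–Shusterman).** Let $g$ be squarefree. For each $\varpi\mid g$ let $\rho_\varpi\ne0$ be simple. Then for $0\le \ell<\deg g$,
$$\Big|\sum_{t\in A_{<\ell}}\prod_{\varpi\mid g}\Psi_{\rho_\varpi}(t)\Big|\le q^{(\ell+1)/2}(2D+2)^{\deg g}.\tag{1}$$

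This is a special case of the main theorem of [SS]. That theorem gives the bound $q^{(\ell+1)/2}(2r+c)^{\deg g}$ for sheaves of rank at most $r$ and conductor at most $c$. The sheaves must be mixed of nonpositive weights, have no finitely supported sections, have no geometric factor $\mathcal L_\psi(ax)$, and have slopes at most $1$ at infinity. The extension by zero of $\mathcal L_\psi(\rho)$ qualifies, since it has weight zero, is unramified at infinity, and is ramified at a finite point. It has $r=1$ and $c\le2D$.

**Lemma 5.** Let $g$ be squarefree. For $\varpi\mid g$ let $\rho_\varpi$ be simple. Let $\Phi_\varpi:A/\varpi\to\mathbb C$ be bounded by $1$ and equal to $\Psi_{\rho_\varpi}$ outside at most $D$ residues. Put $w=\sum_{\rho_\varpi\ne0}\deg\varpi$. Then
$$\sum_{t\in A_{<\ell}}\prod_{\varpi\mid g}\Phi_\varpi(t)\ll C^{\deg g}\big(q^{\ell/2}+q^{\ell-w/2}\big).$$

*Proof.* Write each $\Phi_\varpi$ as $\Psi_{\rho_\varpi}$ plus at most $D$ point masses of size at most $2$, and expand. The absolute values of the coefficients sum to at most $(2D+1)^{\deg g}$.

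Each term restricts $t$ to a class modulo some $g_2\mid g$. If $\deg g_2>\ell$, at most one $t$ remains. Otherwise write $t=t_0+g_2y$ with $\deg y<\ell-\deg g_2$. The summand then has the form in (1). Its modulus $g_3$ is the product of the primes $\varpi\mid g/g_2$ with $\rho_\varpi\ne0$.

If $\ell-\deg g_2<\deg g_3$, apply (1). Otherwise the sum is complete, and Weil's bound gives $C^{\deg g}q^{\ell-\deg g_2-(\deg g_3)/2}$. This suffices because $\deg g_2+\deg g_3\ge w$. ∎

The next lemma will show that our moduli are almost always nearly squarefree.

**Lemma 6.** Fix integers $c_1,\dots,c_D$. Fix also a form $\mathcal Q\in A[X_1,\dots,X_D]$ of degree $R=\binom D2<q$ which is a product of pairwise nonproportional linear forms over $\overline F$. Let
$$\mathcal B=\{x\in A^D:\deg x_i\le\ell+c_i\}.$$
Let $W\in A$ be squarefree and let $1\le j\le\ell/4$. Then all but $O_{\mathcal Q,c_i}(C^{\ell+\deg W}q^{D\ell-j/R})$ elements of $\mathcal B$ satisfy
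$$\deg\mathcal Q(x)\ge R\ell-j,\qquad \operatorname{sq}(W\mathcal Q(x))<j.$$

*Proof.* Choose $v\in k^D$ with $\mathcal Q(v)\ne0$, and factor
$$\mathcal Q(x+\lambda v)=\mathcal Q(v)\prod_{i=1}^R(\lambda-\lambda_i(x)).\tag{2}$$
Partition $\mathcal B$ into cosets of $A_{<\ell-c}\,v$, where $c=\max|c_i|$. If (2) has degree less than $R\ell-j$, then $\deg(\lambda-\lambda_i)<\ell-j/R$ for some $i$. This holds for a proportion $O(q^{-j/R})$ of each coset, which handles the first condition.

For $z\in\bar k$ and $\mu\ge1$, let
$$J(z,\mu)\subset\big(\bar k[T]/(T-z)^{2\mu}\big)^D$$
be the locus where $\operatorname{ord}_z(W\mathcal Q(x))\ge2\mu$. Put $o_z=\operatorname{ord}_z\mathcal Q(v)$.

If (2) vanishes at $z$ to order at least $b$, where $b\le2\mu$, then $\operatorname{ord}_z(\lambda-\lambda_i)\ge(b-o_z)/R$ for some $i$. This leaves at most $R$ choices for the Taylor coefficients of $\lambda$ of index less than $(b-o_z)/R$. So the condition has codimension at least $(b-o_z)/R$. Taking $b=2\mu-1\ge\mu$ gives
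$$\operatorname{codim}J(z,\mu)\ge(\mu-o_z)/R.\tag{3}$$

Let $\Sigma$ be the finite set of $z$ at which $W\mathcal Q(v)$ vanishes or $\mathcal Q|_{T=z}$ has a repeated factor. For $z\notin\Sigma$ we may take $b=2\mu$, which gives codimension at least $2\mu/R$. The codimension is also at least $2$. Indeed, $x(z)$ lies on a reduced hypersurface, and either it is a singular point or $x'(z)$ satisfies a nontrivial affine-linear equation. Averaging the two bounds,
$$\operatorname{codim}J(z,\mu)\ge1+\mu/R\qquad(z\notin\Sigma).\tag{4}$$

Now consider the $x\in\mathcal B\otimes\bar k$ for which $W\mathcal Q(x)$ is divisible by some $\prod(T-z_i)^{2\mu_i}$, with distinct $z_i$ and $\sum\mu_i=j$. Since $2j\le\ell-c$, the space $\mathcal B\otimes\bar k$ surjects onto the product of the corresponding jet spaces. Hence the codimensions add. Letting a point $z_i\notin\Sigma$ vary costs one dimension, which (4) compensates. These $x$ therefore form a set of dimension at most $D\ell-j/R+O(1)$.

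For each possible $j'\ge j$, apply Lemma 4 to the variety of triples $(x,Y,U)$ with $W\mathcal Q(x)=Y^2U$ and $Y$ monic of degree $j'$. There are at most $C(\ell+\deg W)+O(1)$ variables, and the equations have degree at most $\max(R,3)$. On the open set $U\ne0$, the projection to $x$ has finite fibres. The lemma follows. ∎

## 3. Proof of Theorem 2

### 3.1. Set-up

Degrees of divisors of $K$ are measured over $k$. Let $H$ be the pole divisor of $T$, which has degree $D$. The group $\operatorname{Pic}(K)/\langle H\rangle$ is finite. Choose an effective representative $Z$ for each of its elements.

Enlarging $B$ does not change $\mathcal P_m$ for large $m$. We may therefore assume that the discriminant $\Delta$ of $O/A$ divides $B$. We may also assume that $\operatorname{div}B\ge Z$ at all finite places, for every representative $Z$. All ideals in this section are coprime to $B$.

Call an ideal $\mathfrak c$ *cyclic* if $A\to O/\mathfrak c$ is onto. In that case $O/\mathfrak c\cong A/N\mathfrak c$, and we put
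$$E(\mathfrak c)=e(r/N\mathfrak c),\qquad\text{where } r\in A,\quad r\equiv\gamma\pmod{\mathfrak c}.$$
For other ideals put $E(\mathfrak c)=0$. Set
$$R=\binom D2,\qquad\varepsilon=\frac1{100D^3},\qquad j=\lfloor\varepsilon m\rfloor,$$
and assume that all conjugates of $\gamma$ have degree at most $j$.

**Proposition 7.** Let $m/3\le s\le m$, and let $\mathfrak a,\mathfrak a'$ have degree $m-s$.

(I) If $\operatorname{sq}(N\mathfrak a)\le j$, then
$$\sum_{\deg\mathfrak b=s}E(\mathfrak{ab})\ll C^mq^{s-j/R}.$$

(II) If $m-s\ge m/3$ and $\operatorname{sq}(N\mathfrak a\,N\mathfrak a')\le j$, then
$$\sum_{\deg\mathfrak b=s}E(\mathfrak{ab})\overline{E(\mathfrak a'\mathfrak b)}\ll C^mq^{s-j/R}.$$

We prove both parts together in §§3.2–3.4. Put $W=N\mathfrak a$ in case (I), and $W=N\mathfrak a\,N\mathfrak a'$ in case (II).

### 3.2. Splitting the ideals into progressions

View $\mathfrak b$ as an effective divisor avoiding the set $S$ of places above $B$ and $\infty$. It suffices to treat one divisor class. Write the class as $\ell H+Z$, so that $\ell=s/D+O(1)\ge m/(4D)$.

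The ideals in this class are
$$\mathfrak b(\xi)=\operatorname{div}\xi+\ell H+Z,$$
where $\xi\in L(\ell H+Z)$ has exactly the permitted pole order at each place of $S$. Call such $\xi$ *admissible*. Each ideal arises from the same number of $\xi$.

By the splitting of vector bundles on $\mathbb P^1$, there are an $F$-basis $\omega_i$ of $K$ and integers $c_i$, depending only on $Z$, such that
$$L(\ell H+Z)=\Big\{\sum x_i\omega_i: x_i\in A,\ \deg x_i\le\ell+c_i\Big\}.$$
Let $Q=Q(\xi)\in A$ be the determinant of $1,B\xi,\dots,(B\xi)^{D-1}$ in a fixed $A$-basis of $O$. In terms of the conjugates $\xi_1,\dots,\xi_D$ of $\xi$,
$$\Delta Q^2=\prod_{i<i'}B^2(\xi_i-\xi_{i'})^2.\tag{5}$$
By separability the $\xi_i$ are independent linear forms in $x$. So $Q$ is a form to which Lemma 6 applies.

Put $g=B^2WQ$. Call $\xi$ *good* if $\deg Q\ge R\ell-j$ and $\operatorname{sq}(g)\le3j$. Write $B^2W=Y_0^2W_0$ with $W_0$ squarefree, so that $\deg Y_0\le 2j$. Lemma 6, applied with $W_0$, shows that only $O(C^mq^{s-j/R})$ elements are not good. We discard them.

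For good $\xi$ write $g=g_0g_1$, where $g_1$ is the product of the primes dividing $g$ exactly once. Then $B\mid g_0$ and $\deg g_0\le9j$.

Adding an element of $A$ to $\xi$ does not change $Q$. Adding a multiple of $B$ of degree less than $\ell$ preserves admissibility. The good admissible elements are therefore partitioned into progressions
$$\{\xi+t:\ t\in g_0A_{<\ell-9j}\}.\tag{6}$$
It suffices to show that the average of the summand over each progression is $O(C^mq^{-j})$.

### 3.3. A reciprocity formula

Fix a progression (6) and write $\mathfrak b_t=\mathfrak b(\xi+t)$. Let $\gamma_i$ be the image of $\gamma$ under the embedding that sends $\xi$ to $\xi_i$. Define
$$M(X)=\prod_i(X+\xi_i),\qquad G(X)=\sum_i\gamma_i\prod_{i'\ne i}\frac{X+\xi_{i'}}{\xi_{i'}-\xi_i}.$$
Then $G(-\xi)=\gamma$. Since $QO\subset A[B\xi]$, we have $BQG\in A[X]$.

We claim that
$$N\mathfrak b_t=N\mathfrak b_0\cdot N_{K/F}(1+t/\xi)=cM(t),\tag{7}$$
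where $c=N\mathfrak b_0/M(0)$ is a unit away from $B$. Indeed, $t/\xi$ vanishes at every place of $S$. So both sides of the first equality have the same finite valuations and have leading coefficient $1$.

Each $\xi_i$ has degree at most $\ell+O(1)$. Goodness and (5) then give
$$\deg(\xi_i-\xi_{i'})\ge\ell-j-O(1)\qquad(i\ne i').\tag{8}$$
Hence $\deg G(t)\le Dj+O(1)\le s-2$, and so $e(G(t)/N(\mathfrak{ab}_t))=1$.

Partial fractions give $e(x)=\prod_\varpi e_\varpi(x)$ for $x\in F$, where $e_\varpi$ is a character of $F_\varpi/A_\varpi$. Here subscripts denote completions, and $O_\varpi=O\otimes A_\varpi$. It follows that
$$E(\mathfrak{ab}_t)=\prod_\varpi\Phi_{\mathfrak a,\varpi}(t),\qquad \Phi_{\mathfrak a,\varpi}(t)=e_\varpi\Big(\frac{r_\varpi-G(t)}{c\,N\mathfrak a\,M(t)}\Big).\tag{9}$$
In this formula $r_\varpi\in A_\varpi$ is any element congruent to $\gamma$ modulo $\mathfrak{ab}_tO_\varpi$, and $r_\varpi=0$ if $\varpi\mid B$. We set $\Phi_{\mathfrak a,\varpi}(t)=0$ if $\mathfrak{ab}_t$ is not cyclic at $\varpi$.

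**Claim.** The factor $\Phi_{\mathfrak a,\varpi}(t)$ depends only on $t$ modulo $\varpi^{v_\varpi(BQN\mathfrak a)}$. It equals $1$ if $\varpi\nmid BQN\mathfrak a$.

Suppose first that $\varpi\mid B$. Then $1/\xi$ is integral above $\varpi$. By (7), the denominator in (9) is a unit, and it is a polynomial in $t$ over $A_\varpi$. The claim follows from $BQG\in A[X]$.

Now let $\varpi\nmid B$, so that $\varpi$ is unramified. Cyclicity at $\varpi$ means that at most one prime above $\varpi$ divides $\mathfrak{ab}_t$, and that any such prime has relative degree one. The set of these prime divisors depends only on $t\bmod\varpi$. Assuming cyclicity, there are two cases.

* If $\varpi\nmid M(t)$, we may take $r_\varpi$ independent of $t$. Then (9) has the stated period.
* If $\varpi\mid M(t)$, let $\mathfrak p$ be the unique prime in question, and let $\xi_{\mathfrak p}\in O_{\mathfrak p}=A_\varpi$ be the image of $\xi$. Write $M=(X+\xi_{\mathfrak p})M_1$, so that $M_1(t)$ is a unit. Taking $r_\varpi=G(-\xi_{\mathfrak p})$ gives
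$$\Phi_{\mathfrak a,\varpi}(t)=e_\varpi\Big(\frac{G_1(t)}{c\,N\mathfrak a\,M_1(t)}\Big),\qquad G_1=\frac{G(-\xi_{\mathfrak p})-G(X)}{X+\xi_{\mathfrak p}}\in Q^{-1}A_\varpi[X].$$
This again has the stated period.

Finally, if $\varpi\nmid BQN\mathfrak a$, then $O_\varpi=A_\varpi[\xi]$. Cyclicity is then automatic, and both formulas give $1$. This proves the Claim.

### 3.4. Cancellation on a progression

Let $\Phi_\varpi=\Phi_{\mathfrak a,\varpi}$ in case (I), and $\Phi_\varpi=\Phi_{\mathfrak a,\varpi}\overline{\Phi_{\mathfrak a',\varpi}}$ in case (II). By the Claim, the factors with $\varpi\nmid g_1$ are constant on (6).

Let $\varpi\mid g_1$. Then $\Phi_\varpi$ depends only on $t\bmod\varpi$. We show that, away from the at most $D$ roots of $M$ modulo $\varpi$, it equals $\Psi_{\rho_\varpi}$ for a simple $\rho_\varpi$. Congruences between conjugates are taken at a prime above $\varpi$ in the normal closure of $K$. That prime is unramified over $\varpi$.

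*(a) Suppose $\varpi\mid W$*, say $\varpi\mid N\mathfrak a$. Then $\varpi\nmid Q$, so $M$ has distinct roots modulo $\varpi$. By (9), $\rho_\varpi$ is a nonzero multiple of $(r_\varpi-G)/M$, which is simple. It vanishes identically only if all the $\gamma_i$ are congruent.

*(b) Suppose $\varpi\mid Q$.* By (5), exactly one difference is a nonunit, say $\xi_1-\xi_2$, and it has valuation one. By (9), $\rho_\varpi$ is the reduction of $-c^{-1}u\varpi G/M$. Here $u=1/N\mathfrak a$ in case (I), and $u=1/N\mathfrak a-1/N\mathfrak a'$ in case (II). The definition of $G$ gives
$$\frac{\varpi G(X)}{M(X)}\equiv\frac{\varpi}{(\xi_2-\xi_1)\prod_{i>2}(\xi_i-\xi_1)}\cdot\frac{\gamma_1-\gamma_2}{X+\xi_1}.$$
So $\rho_\varpi$ is simple. In case (I) it vanishes only if $\gamma_1\equiv\gamma_2$.

It remains to bound $w=\sum_{\rho_\varpi\ne0}\deg\varpi$ from below. Taking products over ordered pairs, put
$$\Gamma=\prod_{\gamma_i\ne\gamma_{i'}}B(\gamma_i-\gamma_{i'}),\qquad\Pi=\prod_{\gamma_i\ne\gamma_{i'}}B(\xi_i-\xi_{i'}).$$
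The products are nonempty because $\gamma\notin F$. They are integral and Galois invariant, so they are nonzero elements of $A$. Also $\deg\Gamma\le D^2j+O(1)$.

In case (II), part (a) shows that every prime dividing $\gcd(N\mathfrak a,g_1)$ but not $\Gamma$ counts towards $w$. Hence
$$w\ge m/3-(9+D^2)j-O(1).$$

In case (I), we have $\Pi\mid\Delta Q^2\mid g^2$, and (8) gives $\deg\Pi\ge2(\ell-j)-O(1)$. So the primes dividing $\gcd(\Pi,g_1)$ have total degree at least $\ell-10j-O(1)$. Each of them falls under (b) with $\gamma_1\ne\gamma_2$. It therefore counts towards $w$ unless it divides $\Gamma$. Hence
$$w\ge\ell-(10+D^2)j-O(1).$$

In both cases $w\ge m/(8D)$. Moreover $\ell-9j\ge m/(8D)$ and $\deg g_1\le Cm$. Substitute $t=g_0y$ and apply Lemma 5. The average over (6) is $O(C^mq^{-m/(16D)})$, which is $O(C^mq^{-j})$. This proves Proposition 7. ∎

### 3.5. Passing to primes

On ideals coprime to $B$, let $\mu$ be the Möbius function and $\Lambda$ the von Mangoldt function, with $\Lambda(\mathfrak p^i)=\deg\mathfrak p$. Vaughan's identity, with cutoffs at degree $m/3$, reads
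$$\Lambda=\Lambda_\le+\mu_\le*\deg-\mu_\le*\Lambda_\le*1+\mu_>*\Lambda_>*1.$$
It expresses $\sum_{\deg\mathfrak c=m}\Lambda(\mathfrak c)E(\mathfrak c)$ as a sum of $O(m)$ terms
$$\mathcal S=\sum_{\deg\mathfrak a=m-s}\ \sum_{\deg\mathfrak b=s}x_{\mathfrak a}y_{\mathfrak b}E(\mathfrak{ab}),\qquad|x_{\mathfrak a}|,|y_{\mathfrak b}|\le C^m.$$
In each term, either $s\ge m/3$ and $y_{\mathfrak b}=1$, or $m/3<s<2m/3$.

At most $2q^{a-j}$ monic polynomials of degree $a$ have $\operatorname{sq}>j$. Each is the norm of at most $D^a$ ideals, and each such ideal has at most $2^a$ divisors. So Proposition 7 excludes at most $C^mq^{m-s-j}$ ideals $\mathfrak a$ in case (I), and at most $C^mq^{2(m-s)-j}$ pairs in case (II). For these we bound the sum over $\mathfrak b$ by $O(q^s)$.

For terms of the first kind, (I) gives $\mathcal S\ll C^mq^{m-j/R}$. For the second kind, Cauchy–Schwarz in $\mathfrak b$ and (II) give $|\mathcal S|^2\ll C^mq^{2m-j/R}$.

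Proper prime powers contribute $O(mq^{m/2})$, and $E$ vanishes on primes of relative degree greater than one. The sum in Theorem 2 is therefore $O(C^mq^{m-j/(2R)})$. The theorem follows with $\eta=\varepsilon/(4R)$, once $q$ is large in terms of $D$. ∎

## 4. Large common prime factors

From now on $f$ is as in Theorem 1, with leading coefficient $f_d$, and $B=f_d\operatorname{disc}f$. The algebra
$$A[1/B][X_1,\dots,X_i]/(f(X_1),\dots,f(X_i))$$
is finite étale over $A[1/B]$. It is thus a product of rings $O_K[1/B]$, with one field $K=F(\alpha_1,\dots,\alpha_i)$ for each Galois orbit of $i$-tuples of roots of $f$. Fix a representative of each orbit. We obtain the following correspondence.

> $(*)$ For $P\nmid B$, tuples $(a_1,\dots,a_i)$ of roots of $f$ modulo $P$ correspond bijectively to pairs consisting of a representative $(\alpha_1,\dots,\alpha_i)$ and a prime $\mathfrak p$ of its field with $N\mathfrak p=P$. The correspondence is $a_l\equiv\alpha_l\pmod{\mathfrak p}$.

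These primes $\mathfrak p$ are unramified. Distinct roots stay distinct modulo $\mathfrak p$. So for $g\in V_f$ we have $a_2-a_1\equiv g$ if and only if $\alpha_2-\alpha_1=g$.

A *collision* is a triple $(a,b,P)$ with
$$a,b\in\mathcal M_n,\qquad b-a\notin V_f,\qquad\deg P>n,\qquad P\mid f(a),\qquad P\mid f(b).$$
By $(*)$ it determines roots $\alpha,\beta$ and a prime $\mathfrak p$.

**Lemma 8.** There is $h_0=h_0(f)$ such that, for large $n$, every collision with $\deg P\ge n+h_0$ has $1,\alpha,\beta$ linearly independent over $F$.

*Proof.* Otherwise $\beta=\lambda\alpha+\mu$, with $(\lambda,\mu)$ in a fixed finite subset of $F^*\times F$. Irreducibility gives $f(\lambda X+\mu)=\lambda^df(X)$. So this affine map permutes the $d\ge2$ roots and has finite order. Hence $\lambda\in k^*$.

If $h_0$ is large, degrees force the congruence $b\equiv\lambda a+\mu\pmod P$ to be an equality. Since $a$ and $b$ are monic of the same large degree, $\lambda=1$. Then $b-a=\mu\in V_f$, a contradiction. ∎

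**Lemma 9.** Let $\varphi\in A[X]$ have degree at most $D$ and coefficients of degree at most $DN$. Consider the $y\in A_{<N}$ such that $\varphi(y)\ne0$ and some prime $P$ with $\deg P\ge N/2$ satisfies $P^2\mid\varphi(y)$ and $P\nmid\varphi_X(y)$. Their number is at most $C^Nq^{(N+1)/2}$.

*Proof.* Fix $\deg P$, and consider the variety of $(y,P,U)$ with $\varphi(y)=P^2U$ and $P$ monic. Restrict to the open set where $U\neq0$ and $P$ is squarefree and coprime to $\varphi_X(y)$. On this set the projection to $y$ has finite fibres.

At a root $z$ of $P$, the value $y(z)$ is a simple root of $\varphi|_{T=z}$. The derivative $y'(z)=-\varphi_T/\varphi_X$ is then determined. Choose $i=\lfloor N/2\rfloor$ roots of $P$. By Hermite interpolation, they confine $y$ to finitely many affine spaces of dimension $N-2i$. Letting the roots vary shows that the open set has dimension at most $N-i$. Now apply Lemma 4 and sum over $\deg P$. ∎

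**Proposition 10.** For $h_0\le j\le n/(10d^4)$, the number of collisions with $\deg P\ge n+j$ is $O(C^nq^{n-j})$.

*Proof.* Fix $(\alpha,\beta)$ and $m=\deg P$. There are $O(n)$ choices. Write
$$f(a)=PU_1,\qquad f(b)=PU_2.\tag{10}$$
In $A/P$ put $x=U_1/f_X(a)$ and $y=U_2/f_X(b)$. Define
$$\mathcal L=\{(u,v)\in A^2:uy\equiv vx\pmod P\}.$$

*Case 1: $\mathcal L$ has no nonzero vector in $A_{<j}^2$.* Then $(x,y)\ne(0,0)$, so $\mathcal L$ has index $q^m$. A reduced basis of $\mathcal L$ has degrees $\lambda_1,\lambda_2\ge j$ with $\lambda_1+\lambda_2=m$. Therefore
$$\dim_k(\mathcal L\cap A_{<n}^2)=(n-\lambda_1)_++(n-\lambda_2)_+\le\max(n-j,2n-m)=n-j.$$

View (10) as a system of equations in the coefficients of $a,b,P,U_1,U_2$, with $a,b,P$ monic of the given degrees. There are at most $Cn$ variables, and the equations have degree at most $d$. A tangent vector at our point satisfies
$$f_X(a)\dot a=U_1\dot P+P\dot U_1,\qquad f_X(b)\dot b=U_2\dot P+P\dot U_2.$$
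Thus $(\dot a,\dot b)\equiv(x,y)\dot P\pmod P$, and so $(\dot a,\dot b)\in\mathcal L\cap A_{<n}^2$. This pair determines $\dot P$, because $\deg\dot P<m$. It then determines $\dot U_1$ and $\dot U_2$.

The tangent space therefore has dimension at most $n-j$, and the same bound holds for the local dimension. By Lemma 4 there are at most $C^nq^{n-j}$ such collisions.

*Case 2: $\mathcal L$ contains a nonzero $(u,v)\in A_{<j}^2$.* There are at most $q^{2j}$ choices of $(u,v)$; fix one. Taylor's formula gives $a-\alpha\equiv Px$ and $b-\beta\equiv Py$ modulo $\mathfrak p^2$. Hence
$$Y:=B(ub-va)\equiv\gamma:=B(u\beta-v\alpha)\pmod{\mathfrak p^2}.$$
The element $\gamma$ is integral, and $\gamma\notin F$ by Lemma 8. Let $\varphi\in A[X]$ be its minimal polynomial, which has degree at most $d^2$. Then $\varphi(Y)\ne0$ and $P^2\mid\varphi(Y)$.

The conjugates of $\gamma$ have degree at most $j+O(1)$. So the nonzero discriminant of $\varphi$ has degree at most $d^4j+O(1)<m$. It follows that $P\nmid\varphi_X(Y)$.

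Lemma 9, with $N=n+j+\deg B$, leaves $O(C^nq^{(n+j)/2})$ choices for $Y$. Each gives $O(1)$ choices for the prime $P\mid\varphi(Y)$, and each $P$ gives at most $d^2$ pairs $(a,b)$. The total is $O(C^nq^{n/2+5j/2})$, which is $O(C^nq^{n-j})$. ∎

## 5. Proofs of Theorems 1 and 3

Let $\eta=\min_{2\le D\le d!}\eta(D)$, and put
$$\delta=\tfrac12\min\Big(\frac\eta4,\frac1{10d^4}\Big).$$
Let $\Omega$ be the compositum of the splitting field of $f$ and the Carlitz cyclotomic field of conductor $B$. Let $\tau$ be the degree over $k$ of the constant field of $\Omega$. The Frobenius class of $P\nmid B$ in $\Omega/F$ determines $P\bmod B$. It also determines how $P$ splits in each field occurring in $(*)$.

We use Chebotarev's theorem in the following form [FJ]. For each class function $\chi$ on $\operatorname{Gal}(\Omega/F)$,
$$m\sum_{\deg P=m,\ P\nmid B}\chi(\mathrm{Frob}_P)=c_\chi(m)q^m+O_\chi(q^{m/2}),\tag{11}$$
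where $c_\chi$ has period $\tau$.

Let $\rho_f(g)$ be the number of roots of $f$ modulo $g$. Let $\tau_1\mid\tau$ be the degree of the constant field of $F(\alpha)$, where $f(\alpha)=0$. The prime ideal theorem gives
$$m\sum_{\deg P=m}\rho_f(P)=\tau_1\mathbf 1_{\tau_1\mid m}\,q^m+O(q^{m/2}).\tag{12}$$

Finally put $\nu(P)=\#\{a\in\mathcal M_n:P\mid f(a)\}$. The group $V_f$ acts freely on the roots of $f$, so it is finite. For large $n$ it acts freely on $\mathcal M_n$, so $|V_f|$ divides $\nu(P)$.

### 5.1. Primes just above the sample size

Let $m=n+h$ with $1\le h\le\eta m/2$. For a tuple of roots $\boldsymbol\alpha=(\alpha_1,\dots,\alpha_i)$, with field $K=F(\boldsymbol\alpha)$, put
$$\mathcal N_{\boldsymbol\alpha}(m,h)=m\,\#\{\mathfrak p\in\mathcal P_m:\ r_{\alpha_l}(\mathfrak p)\in\mathcal M_n\text{ for all }l\}.$$
For $r\in A_{<m}$ and $\deg P=m$, orthogonality gives
$$\mathbf 1_{r\in\mathcal M_n}=q^{-h}\sum_{u\in A_{<h}}e\Big(\frac{u(r-T^n)}P\Big),$$
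and in this sum $e(uT^n/P)=e(u/T^h)$. Writing $\gamma=\sum u_l\alpha_l$, we obtain
$$\mathcal N_{\boldsymbol\alpha}(m,h)=q^{-ih}\sum_{\mathbf u\in A_{<h}^i}e\Big(-\frac{\sum u_l}{T^h}\Big)\ m\sum_{\mathfrak p\in\mathcal P_m}e\Big(\frac{r_\gamma(\mathfrak p)}{N\mathfrak p}\Big).\tag{13}$$

By Theorem 2, the terms with $\gamma\notin F$ contribute $O(mq^{(1-\eta)m})$ in total.

If $\gamma\in F$, then $\gamma=w/B$ with $w\in A$. Write $Br_\gamma(\mathfrak p)=w+Py$, where $P=N\mathfrak p$. Since $\deg\gamma\le m-2$,
$$e(r_\gamma(\mathfrak p)/P)=e(y/B)=e(-w\overline P/B),$$
where $\overline P$ is the inverse of $P$ modulo $B$. So (11) applies, with one of finitely many class functions. Uniformly in $h$, we conclude that
$$\mathcal N_{\boldsymbol\alpha}(m,h)=\theta_{\boldsymbol\alpha}(m,h)q^m+O(mq^{(1-\eta)m}),\tag{14}$$
where $\theta_{\boldsymbol\alpha}(m,h)$ has period $\tau$ in $m$.

If $1,\alpha_1,\dots,\alpha_i$ are linearly independent over $F$, then only $\mathbf u=0$ gives $\gamma\in F$. In that case $\theta_{\boldsymbol\alpha}\ll q^{-ih}$.

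**Proof of Theorem 3.** Take $i=1$ in (13) and use (12). For $1\le h\le\eta n/4$ this gives
$$m\sum_{\deg P=m}\nu(P)=\tau_1\mathbf 1_{\tau_1\mid m}\,q^n+O(q^{(1-\eta/2)n}).$$
Divide by $mq^n$ and sum over $m$ to get the limit. The last assertion follows because $f(a)$ has at most $d$ prime factors of degree greater than $n$. ∎

### 5.2. The total loss from collisions

For $h\ge1$ define
$$\mathcal X(n,h)=\sum_{\deg P=n+h}\deg P\,\Big(\frac{\nu(P)}{|V_f|}-1\Big)_+.$$
For an integer $0\le z\le d$ we have
$$(z-1)_+=\sum_{i=2}^d(-1)^i\binom zi.$$
When $z=\nu(P)/|V_f|$, the number $i!\,|V_f|^i\binom zi$ counts the ordered $i$-tuples in $\mathcal M_n$ of roots modulo $P$ that are pairwise distinct modulo $V_f$.

By $(*)$, $\mathcal X(n,h)$ is therefore a fixed linear combination of the $\mathcal N_{\boldsymbol\alpha}(m,h)$, with $m=n+h$. For $h\le\eta m/2$, (14) gives
$$\mathcal X(n,h)=\theta(m,h)q^m+O(mq^{(1-\eta)m}),\tag{15}$$
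where $\theta$ has period $\tau$ in $m$.

For $h\ge h_0$, Lemma 8 bounds $\mathcal X(n,h)$ by the sum of $\mathcal N_{(\alpha,\beta)}(m,h)$ over pairs with $1,\alpha,\beta$ independent. Thus
$$0\le\mathcal X(n,h)\ll q^{m-2h}+mq^{(1-\eta)m}.$$
Fix $h$ and let $m\to\infty$ in a residue class modulo $\tau$. Comparison with (15) shows that $\theta(m,h)\ll q^{-2h}$, uniformly. Hence
$$\Theta(n)=\sum_{h\ge1}q^h\theta(n+h,h)$$
converges, and it has period $\tau$.

Put $j=\lfloor2\delta n\rfloor$. Use (15) for $h<j$ and Proposition 10 for $h\ge j$. The errors total $O(q^{(1-\eta/2)n}+C^nq^{n-j})$. For $q$ large in terms of $d$, it follows that
$$\sum_{h\ge1}\mathcal X(n,h)=\Theta(n)q^n+O(q^{(1-\delta)n}).\tag{16}$$

### 5.3. Proof of Theorem 1

We first remove the higher prime powers. We claim that
$$\sum_{\substack{P,\ i\ge2\\ \deg P^i>n}}\deg P\cdot\#\{a\in\mathcal M_n:P^i\mid f(a)\}\ll q^{3n/4}.\tag{17}$$
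By Hensel's lemma, $\rho_f(P^i)\ll1$ uniformly (see [EL, §2]). So the primes of degree at most $2n/3$ contribute $O(nq^{2n/3})$. The others contribute $O(C^nq^{n/2})$, by Lemma 9 with $\varphi=f$ and $N=n+1$. This proves (17) for large $q$.

Proper prime powers of degree at most $n$ contribute $O(nq^{n/2})$ to $\deg L_f(n)$. Hence
$$\deg L_f(n)=\deg\operatorname{rad}L_f(n)+O(q^{3n/4}).$$

A prime of degree at most $n$ divides $L_f(n)$ exactly when $\rho_f(P)>0$. This gives the identity
$$\deg\operatorname{rad}L_f(n)=\sum_{\substack{\deg P\le n\\ \rho_f(P)>0}}\deg P+\frac1{|V_f|}\sum_{\deg P>n}\nu(P)\deg P-\sum_{h\ge1}\mathcal X(n,h).\tag{18}$$

By (11), the first sum is $\kappa_1(n)q^n+O(q^{n/2})$, where $\kappa_1$ has period $\tau$.

For the second sum, factor $\prod_{a\in\mathcal M_n}f(a)$ and use (17):
$$(dn+\deg f_d)q^n=q^n\sum_{\deg P^i\le n}\frac{\rho_f(P^i)\deg P}{q^{i\deg P}}+\sum_{\deg P>n}\nu(P)\deg P+O(q^{3n/4}).$$
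By (12) and the bound $\rho_f(P^i)\ll1$, the first sum on the right equals
$$\tau_1\lfloor n/\tau_1\rfloor+\text{const}+O(q^{-n/2}).$$
Therefore
$$\sum_{\deg P>n}\nu(P)\deg P=(d-1)nq^n+\kappa_2(n)q^n+O(q^{3n/4}),$$
where $\kappa_2$ has period $\tau_1$.

Inserting these estimates and (16) into (18) proves the asymptotic formula, with
$$\kappa_f=\kappa_1+\frac{\kappa_2}{|V_f|}-\Theta.$$

If $f$ is monic, every $\gamma\in F$ occurring in (13) lies in $A$, so its phase is $1$. We may then take $\Omega$ to be the splitting field alone. If its constant field is $k$, then $\tau=1$ and $\kappa_f$ is constant. ∎
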